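\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[An effective Chebotarev theorem for Gauss sums]{An effective Chebotarev theorem for Gauss sums and theta coefficients}
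\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove versions of Chebotarev's density theorem in which each prime is weighted by a Gauss sum of any fixed order, or by a Fourier coefficient of Kubota's theta series. The error terms save a power of $x$ that does not depend on the extension $L$, and they involve the discriminant $d_L$ only through its logarithm. For theta coefficients of every order, and in particular for cubic Gauss sums, we obtain an asymptotic formula with exponent $3/4$ in the error term. This determines Patterson's bias in every Chebotarev class, and shows that in some classes it is negative. We also show that Kummer's cubic sum takes both signs in each admissible class at primes $p\ll(\log d_L)^{12+\eps}$. The proofs express the weights through short character sums, and use the recent proofs of Artin's holomorphy conjecture and the extended Riemann hypothesis.
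\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be a Galois extension of number fields with group $G$. We write $n_L$ and $d_L$ for the degree and the absolute discriminant of $L$, and put $\Delta_L=d_L^{1/n_L}$. Given a class function $\phi=\sum_\chi\hat\phi(\chi)\chi$ on $G$, let $\phi(\pp)$ be its value at the Artin symbol $\sigma_\pp$, with $\phi(\pp)=0$ if $\pp$ ramifies. Its Littlewood norm \cite{Be} is
\[
\lambda(\phi)=\sum_\chi|\hat\phi(\chi)|\,\chi(1).
\]
We have $|\phi|\le\lambda(\phi)$, and $\lambda(\phi)\le|C|^{1/2}$ if $\phi$ is the indicator function of a union $C$ of conjugacy classes.

Lagarias and Odlyzko \cite{LO} gave the first effective form of Chebotarev's theorem. Das, Kadiri and Ng \cite{DKN} made it explicit, in the range $\log x\gg n_L(\log\Delta_L)^2$. They single out the unknown holomorphy of Artin $L$-functions as a main obstacle to going further. Since then, the following has been proved (see \cite{AH,ERH}).

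\begin{theoremA}
The Artin $L$-function of every non-trivial irreducible character is entire. The non-trivial zeros of every Dedekind zeta function lie on the line $\Re s=1/2$.
\end{theoremA}

By the work of Murty, Murty and Saradha \cite{MMS}, it follows that
\begin{equation}\label{cheb}
\sum_{\N\pp\le x}\phi(\pp)\log\N\pp=\hat\phi(1)x+O_K\big(\lambda(\phi)\,x^{1/2}(\log x)\log(\Delta_Lx)\big).
\end{equation}
So Artin symbols are equidistributed once $x$ exceeds a fixed power of $\log d_L$. It is natural to ask next whether this uniformity survives when the primes carry a weight that is not given by an Artin symbol. The oldest such weight is Kummer's sum
\[
S_p=\sum_{a\bmod p}e^{2\pi i a^3/p},\qquad |S_p|\le2\sqrt p .
\]
We answer the question for $S_p$ and for its two classical generalizations.

Fix $n\ge3$, a number field $K$ containing the $n$th roots of unity, and a finite set $S$ of places as in Section~\ref{notation}. Let $g(r,c)$ be the Gauss sum of order $n$ over the ring $\OO_S$ of $S$-integers. The primes outside $S$ are covered by finitely many sets $\mathcal P_\kappa$, each defined by ray class conditions, and each $\pp\in\mathcal P_\kappa$ has a distinguished generator $\varpi$. We put
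\begin{equation}\label{deftau}
\tilde g(\pp)=\frac{g(1,\varpi)}{\sqrt{\N\pp}},\qquad
\tau(r)=(\N r)^{\frac1{2n}}\Res_{s=1/n}\ \sum_{c}\frac{g(r,c)\Psi(c)}{(\N c)^{1+s}} .
\end{equation}
Here $\Psi$ is a fixed element of the finite-dimensional space $\mathcal M$ of Section~\ref{kubota}. The numbers $\tau(r)$ are the Fourier coefficients of Kubota's theta series. For $n=3$ and squarefree $r$ they are multiples of Gauss sums. For $n\ge4$ the Hecke relations do not determine $\tau(\varpi)$.

\begin{theorem}\label{thm1}
Suppose that $-1$ is an $n$th power in $K$. For every Galois extension $L/K$, every class function $\phi$ and all $x\ge2$, we have
\[
\sum_{\substack{\pp\in\mathcal P_\kappa\\ \N\pp\le x}}\tau(\varpi)\phi(\pp)\log\N\pp
=\frac{2n}{2n-1}B_\kappa(\phi)\,x^{1-\frac1{2n}}+O\big(\lambda(\phi)\,x^{3/4}(\log x)\log(\Delta_Lx)\big),
\]
where $B_\kappa(\phi)\ll\lambda(\phi)$ is the finite sum \eqref{defB}. The implied constants depend only on $K$, $n$, $S$ and $\Psi$.
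\end{theorem}

For $n=3$ we evaluate the main term. Let $F=\Q(\omega)$, where $\omega=e^{2\pi i/3}$. An element of $\mathbb Z[\omega]$ is \emph{primary} if it is $\equiv1\bmod 3$. For primary $c$ and non-zero $m\in\mathbb Z[\omega]$, put
\[
g(m,c)=\sum_{a\bmod c}\leg ac_3e^{2\pi i\operatorname{Tr}(ma/c)},\qquad \tilde g(c)=\frac{g(1,c)}{\sqrt{\N c}},\qquad
R(m)=\Res_{s=1/3}\sum_{c\text{ primary}}\frac{g(m,c)}{(\N c)^{1+s}} .
\]
Let $\mathcal E=\{\omega^i(\sqrt{-3})^j:0\le i,j\le2\}$, and let $\chi_m$ be the cubic character $\pp\mapsto(m/\pp)_3$. We set $\hat\phi(\psi)=0$ for any character $\psi$ that does not factor through $G$.

\begin{theorem}\label{thm2}
For every Galois extension $L/F$, every class function $\phi$ and all $x\ge2$, we have, with an absolute implied constant,
\[
\sum_{\substack{\varpi\text{ primary prime}\\ \N\varpi\le x}}\tilde g(\varpi)\phi(\varpi)\log\N\varpi
=\frac65B(\phi)\,x^{5/6}+O\big(\lambda(\phi)\,x^{3/4}(\log x)\log(\Delta_Lx)\big).
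\]
Here
\[
B(\phi)=\sum_{\eta\in\mathcal E}\ \sum_{\substack{c\text{ primary}\\ \text{squarefree}}}b(\eta c)\,\hat\phi(\overline{\chi}_{\eta c}),\qquad b(m)=\frac{4\sqrt3\,\zeta_F(2)}{\pi}R(m).
\]
In particular, for $c$ primary and squarefree,
\[
b(c)=b(1)\,\frac{\overline{\tilde g(c)}}{(\N c)^{1/6}},\qquad b(1)=\frac{(2\pi)^{2/3}}{3\,\Gamma(2/3)}.
\]
\end{theorem}

\begin{corollary}\label{cor1}
Let $L/\Q$ be Galois with group $G$, and let $C$ be a conjugacy class. Suppose that $\omega\notin L$ and that $G$ has no quotient of order $3$. For all $x\ge2$,
\[
\sum_{\substack{p\le x\\ \sigma_p=C}}\frac{S_p}{\sqrt p}\log p
=\frac{|C|}{|G|}\cdot\frac{2(2\pi)^{2/3}}{5\,\Gamma(2/3)}\,x^{5/6}+O\big(|C|^{1/2}x^{3/4}(\log x)\log(\Delta_Lx)\big).
\]
\end{corollary}

Without such hypotheses on $L$, even the sign of the bias can change.

\begin{corollary}\label{cor2}
Let $\mathcal A$ be the set of primes $p\equiv1\bmod3$ modulo which $20$ and $44$ are cubes and $2$ is not. Then
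\[
\sum_{\substack{p\le x\\ p\in\mathcal A}}\frac{S_p}{\sqrt p}\log p=\frac{4\,b(1)\,\vartheta}{45}\,x^{5/6}+O\big(x^{3/4}(\log x)^2\big),
\]
where $\vartheta=\Re\prod_{q\in\{2,5,11\}}(1+\omega q^{-1/3})=-0.247\ldots$
\end{corollary}

For Gauss sums of higher order we obtain an upper bound with the same uniformity.

\begin{theorem}\label{thm3}
Let $n\ge4$ and $\eps>0$. For every Galois extension $L/K$, every class function $\phi$ and all $x\ge2$, we have
\[
\sum_{\substack{\pp\in\mathcal P_\kappa\\ \N\pp\le x}}\tilde g(\pp)\phi(\pp)\log\N\pp\ll_{K,n,S,\eps}\lambda(\phi)\,x^{1-\frac1{2n}+\eps}\log(2\Delta_L).
\]
\end{theorem}

Theorem~\ref{thm2} and the case $n=6$ of Theorem~\ref{thm3} give an analogue, for Kummer sums, of the bound for the least prime in a Chebotarev class.

\begin{corollary}\label{cor3}
For every $\eps>0$ there is a constant $c(\eps)$ with the following property. Let $L/\Q$ be Galois with $\omega\in L$, let $C$ be a conjugacy class fixing $\omega$, and let $x\ge c(\eps)(\log d_L)^{12+\eps}$. Count the primes $p\le x$ with $\sigma_p=C$, each with weight $\log p$. Then a proportion at least $1/25$ of them satisfy $S_p>0.9\sqrt p$, and a proportion at least $1/25$ satisfy $S_p<-0.9\sqrt p$.
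\end{corollary}

\begin{remark}
All of these results use Theorem~A, whose proofs date from December 2026. A reader who prefers to regard it as a hypothesis may read them as conditional on it. Apart from Theorem~A, we use only results published before 2026.
\end{remark}

\begin{remark}
The results have two limitations. First, unlike \cite{DKN}, we do not compute the implied constants. Second, we do not prove full equidistribution of $\tilde g(\varpi)$ in the range of Corollary~\ref{cor3}. We control only its first two moments, since the third involves a Hecke character of infinite order, which Theorem~A does not cover.
\end{remark}

\subsection{A history of the problem}

In 1846 Kummer noticed that $S_p$ is more often large and positive than large and negative. Heath-Brown and Patterson \cite{HBP} proved that $\tilde g(\varpi)$ is nevertheless equidistributed on the unit circle. Patterson \cite{P78} conjectured that the observation is explained by a secondary term of order $x^{5/6}$, and Heath-Brown \cite{HB} proved the upper bound $x^{5/6+\eps}$. Dunn and Radziwi\l\l\ \cite{DR} proved Patterson's conjecture under the Riemann hypothesis for Hecke $L$-functions over $F$, without a power saving in the error term. The case $L=F$ of Theorem~\ref{thm2} supplies the error term $x^{3/4}(\log x)^2$, and it needs the Riemann hypothesis only for characters of finite order over $F$.

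For higher orders, Patterson \cite{P87} obtained a power saving over any fixed field. David, Dunn, Hamieh and Lin \cite{DDHL} reached the exponent $5/6+\eps$ for $n=4$ over $\Q(i)$, which is better than Theorem~\ref{thm3} for that one field. These arguments decompose the sum over primes into linear and bilinear sums. To detect an Artin symbol they have to be carried out over a subfield of $L$, and their constants then depend on that field. They do not reach values of $x$ as small as a power of $\log d_L$.

\subsection{Remarks on the method}

\begin{remark}
We do not decompose the sum over primes. Instead we use an \textbf{explicit formula for each weight}. The number $\tau(\varpi)$ is the residue of a Dirichlet series of conductor $\N\varpi$. The functional equation therefore writes it as a sum of length $(\N\varpi)^{1/2}$. By reciprocity each term is a Hecke character of $\varpi$, so \eqref{cheb} applies term by term. The cost is the total mass of the coefficients, which is $x^{1/4}$. Rapidly convergent series for these residues have been used to compute them numerically, for example by Eckhardt and Patterson \cite{EP} and by Br\"oker and Hoffstein \cite{BH}. What we add is their use over primes.
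\end{remark}

\begin{remark}
For Theorem~\ref{thm3} we view the quotient of two Gauss sums as a \textbf{root number}, and average over the second prime to isolate the $n$th powers in a character sum. The idea of amplifying by means of perfect powers comes from the proof of the quasi-Riemann hypothesis in \cite{OAI}.
\end{remark}

\section{Notation and parameters}\label{notation}

\subsection{Residue symbols}

The set $S$ contains the archimedean places and those dividing $nd_K$, and is large enough for $\OO_S$ to be a principal ideal domain. Put $K_S=\prod_{v\in S}K_v$, and $\N c=\#(\OO_S/c\OO_S)$ for non-zero $c\in\OO_S$. A sum over $c$ runs over one generator of each non-zero ideal of $\OO_S$.

We identify the $n$th roots of unity in $K$ with those in $\mathbb C$. The symbol $(a/c)$ is the $n$th power residue symbol, which is $0$ unless $a$ and $c$ are coprime. The Hilbert symbols are normalized by $(a,b)_\pp=(a/\pp)^{v_\pp(b)}$ when $\pp\notin S$ and $v_\pp(a)=0$. For coprime $a,b\in\OO_S$ the reciprocity law reads
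\begin{equation}\label{recip}
\leg ab=\leg ba\prod_{v\in S}(b,a)_v .
\end{equation}
For $a\in K^\times$, let $\chi_a$ be the idele class character $x\mapsto\prod_v(a,x_v)_v$. It ramifies at $\pp\notin S$ exactly when $n\nmid v_\pp(a)$. If $a\in\OO_S$, its conductor has norm $O(\N a)$.

For $\kappa\in K_S^\times/K_S^{\times n}$, let $\mathcal P_\kappa$ be the set of primes $\pp\notin S$ such that $\pp\OO_S$ has a generator $\varpi$ in $\kappa$. An $S$-unit lying in $K_S^{\times n}$ defines an unramified Kummer extension in which $S$ splits. Since $\OO_S$ is principal, that unit is an $n$th power. Hence $\varpi$ is unique up to $n$th powers of units, and $\tilde g(\pp)$ and $\tau(\varpi)$ are well defined. The set $\mathcal P_\kappa$ consists of the primes in one class of the finite group
\[
H=\mathbb A_K^\times\Big/K^\times K_S^{\times n}\prod_{v\notin S}\OO_v^\times\ \cong\ K_S^\times/\OO_S^\times K_S^{\times n}.
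\]

\subsection{Gauss sums and Kubota's series}\label{kubota}

Let $\prod_ve_v$ be the standard character of $\mathbb A_K/K$, with $e_v(z)=e^{-2\pi i(z+\bar z)}$ at complex places. Put $e_S=\prod_{v\in S}\overline{e_v}$ and
\[
g(r,c)=\sum_{a\bmod c}\leg ac e_S\Big(\frac{ra}c\Big),\qquad g(c)=g(1,c).
\]
We use the following standard facts (see \cite{BB}). We have $|g(c)|=(\N c)^{1/2}$ if $c$ is squarefree, and $g(c)=0$ otherwise. For $(r',c)=(c,c')=1$,
\begin{equation}\label{gauss}
g(rr',c)=\overline{\leg{r'}c}g(r,c),\qquad g(r,cc')=\leg c{c'}\leg{c'}cg(r,c)g(r,c').
\end{equation}
For a prime $\varpi$ and $k\ge1$, the sum $g(\varpi,\varpi^k)$ vanishes unless $k=2$.

Let $\mathcal M$ be the space of functions $\Psi$ on $K_S^\times/K_S^{\times n}$ such that $\Psi(uc)=\overline{(u/c)}\,\Psi(c)$ for all $u\in\OO_S^\times$ and non-zero $c\in\OO_S$. For such $\Psi$, the product $g(r,c)\Psi(c)$ depends only on the ideal $c\OO_S$. Fix a basis $(\Psi_j)$ of $\mathcal M$, and define
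\[
D(s,r;\Psi)=\sum_c\frac{g(r,c)\Psi(c)}{(\N c)^{1+s}},\qquad
\mathcal G(s)=\Big((2\pi)^{-(n-1)s}\frac{\Gamma(ns)}{\Gamma(s)}\Big)^{n_K/2}\zeta_K(ns+1).
\]
Note that $\Gamma(ns)/\Gamma(s)=\Gamma(ns+1)/(n\Gamma(s+1))$. By the functional equation of $\zeta_K$, the only poles of $\mathcal G$ are therefore simple poles at $s=0$ and $s=-1/n$. Also $\mathcal G(1/n)\ne0$.

The next result is due to Kubota and to Kazhdan and Patterson \cite{KP}. We use the form given by Brubaker and Bump \cite{BB}, whose $2s-1$ is our $s$.

\begin{theoremB}
Suppose that $-1$ is an $n$th power in $K$. The function $\Lambda(s,r;\Psi)=\mathcal G(s)D(s,r;\Psi)$ is holomorphic on $\mathbb C$ apart from at most simple poles at $s=\pm1/n$, and is bounded in vertical strips away from these points. Given $\Psi$ and $\kappa$, there are polynomials $P_j(s)$ in the quantities $(\N\pp)^{\pm s}$, $\pp\in S$, such that for all $r\in\OO_S$ in the class $\kappa$,
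\begin{equation}\label{FE}
\Lambda(s,r;\Psi)=(\N r)^{-s}\sum_jP_j(s)\Lambda(-s,r;\Psi_j).
\end{equation}
\end{theoremB}

In the cubic case Patterson \cite{P77} computed the residues (see also \cite{HB,DR}).

\begin{theoremC}
For $\eta\in\mathcal E$ and $c$ primary and squarefree,
\[
R(\eta c)=R(\eta)\,\frac{\overline{g(\eta,c)}}{(\N c)^{2/3}},\qquad R(1)=\frac{(2\pi)^{5/3}}{8\cdot3^{3/2}\,\Gamma(2/3)\,\zeta_F(2)}.
\]
\end{theoremC}

No implied constant below depends on $L$ or $\phi$. The value of $\eps$ may change from line to line.

\section{An explicit formula for $\tau(r)$}

In this section $-1$ is an $n$th power in $K$. Fix $\Psi$ and $\kappa$, and put
\[
\Psi^*=-\frac{\Res_{s=-1/n}\mathcal G(s)}{\mathcal G(1/n)}\sum_jP_j(1/n)\Psi_j\ \in\mathcal M.
\]

\begin{proposition}\label{formula}
There are smooth functions $V_c$ on $(0,\infty)$, depending on $c$ only through its class in $K_S^\times/K_S^{\times n}$, such that for all $r\in\OO_S$ in the class $\kappa$,
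\begin{equation}\label{explicit}
\tau(r)=\sum_c\frac{g(r,c)}{\N c}\,V_c\Big(\frac{\N c}{\sqrt{\N r}}\Big).
\end{equation}
For all $y>0$ and $A>0$ they satisfy
\begin{equation}\label{Vbounds}
|V_c(y)|+y|V_c'(y)|\ll_A(1+y)^{-A},\qquad V_c(y)=\Psi^*(c)\,y^{1/n}+O(y^{1/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi(s)=s(s+1/n)e^{s^2}$. We integrate $\Lambda(s,r;\Psi)(\N r)^{s/2}\Phi(s)$ over the line $\Re s=2$, and move the line to $\Re s=-2$. The only pole crossed is at $s=1/n$, and its residue is $\mathcal G(1/n)\Phi(1/n)\tau(r)$. On the new line we replace $s$ by $-s$ and apply \eqref{FE}. This gives
\[
\mathcal G(\tfrac1n)\Phi(\tfrac1n)\tau(r)=\frac1{2\pi i}\int_{(2)}\Big(\Lambda(s,r;\Psi)\Phi(s)-\sum_jP_j(-s)\Lambda(s,r;\Psi_j)\Phi(-s)\Big)(\N r)^{s/2}\,ds.
\]
The Dirichlet series converge absolutely on this line, because $|g(r,c)|\le\N c$. Expanding them gives \eqref{explicit}, with
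\[
V_c(y)=\frac1{\mathcal G(\frac1n)\Phi(\frac1n)}\cdot\frac1{2\pi i}\int_{(2)}\mathcal G(s)\Big(\Psi(c)\Phi(s)-\sum_jP_j(-s)\Psi_j(c)\Phi(-s)\Big)y^{-s}\,ds .
\]
Since $\Phi(0)=\Phi(-1/n)=0$, the integrand has at most one pole, at $s=-1/n$, and this pole contributes $\Psi^*(c)y^{1/n}$. The lines $\Re s=0$ and $\Re s=A$ give the first bound in \eqref{Vbounds}. The line $\Re s=-1/2$ gives the second.
\end{proof}

\begin{corollary}\label{atprimes}
For $\pp\in\mathcal P_\kappa$ we have
\[
\tau(\varpi)=\sum_ca_c(\N\pp)\,\overline{\leg\varpi c}+O\Big(\frac1{(\N\pp)^{2}}\Big),\qquad\text{where}\quad a_c(t)=\frac{g(c)}{\N c}V_c\Big(\frac{\N c}{\sqrt t}\Big).
\]
\end{corollary}

\begin{proof}
The identity $g(\varpi,c)=\overline{(\varpi/c)}\,g(c)$ holds unless $\varpi^2\mid c$. In that case $\N c\ge(\N\pp)^2$, and such terms are negligible by \eqref{Vbounds}.
\end{proof}

\section{Preliminary results}

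\subsection{Chebotarev's theorem twisted by a residue symbol}

\begin{lemma}\label{twisted}
For each non-zero $a\in\OO_S$ there is a constant $\mu_\phi(a)$ such that, for all $t\ge1$,
\[
\sum_{\substack{\pp\in\mathcal P_\kappa\\ \N\pp\le t}}\phi(\pp)\leg a\pp\log\N\pp=\mu_\phi(a)\,t+O\big(\lambda(\phi)\,t^{1/2}\log(2t)\log(2t\Delta_L\N a)\big).
\]
Moreover:
\begin{enumerate}
\item If $a$ runs over elements whose ideals $a\OO_S$ are distinct modulo $n$th powers, then only finitely many $\mu_\phi(a)$ are non-zero, and $\sum_a|\mu_\phi(a)|\le\lambda(\phi)$.
\item For $L=K$ and $\phi=1$, we have $\mu_1(1)=1/|H|$, and $\mu_1(a)=0$ unless $a\OO_S$ is an $n$th power.
\end{enumerate}
\end{lemma}

\begin{proof}
For a character $\chi$ of $G$ with Artin conductor $\mathfrak f(\chi)$, let $A(\chi)=d_K^{\chi(1)}\N\mathfrak f(\chi)$. Let $G_i$ be the ramification groups at $\pp$, and put $f_\pp=\sum_{G_i\ne1}|G_i|/|G_0|$. The exponent of $\pp$ in $\mathfrak f(\chi)$ is at most $\chi(1)f_\pp$. Its exponent in the discriminant of $L/K$ is at least $|G|f_\pp/2$. Hence
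\[
\log A(\chi)\le2\chi(1)n_K\log\Delta_L,\qquad \sum_{\pp\text{ ramified}}\log\N\pp\le2n_K\log\Delta_L .
\]

We expand $\phi$ in irreducible characters $\chi$, and detect $\mathcal P_\kappa$ with the characters $\nu$ of $H$. Each product $\xi=\chi\nu\chi_a$ is an irreducible Artin character, and $\log A(\xi)\ll\chi(1)\log(2\Delta_L\N a)$. By Theorem~A and \cite[Theorem~5.15]{IK} (see also \cite[\S3]{MMS}),
\[
\sum_{\N\pp\le t}\xi(\pp)\log\N\pp=\mathbf 1_{\xi=1}\,t+O\big(\chi(1)\,t^{1/2}\log(2t)\log(2t\Delta_L\N a)\big).
\]
The error term absorbs the prime powers, and also the primes that ramify in $L$, divide $a$ or lie in $S$. Summing over $\chi$ and $\nu$ gives the estimate, with
\[
|\mu_\phi(a)|\le\frac1{|H|}\sum_\nu|\hat\phi(\overline{\nu\chi_a})| .
\]
The characters $\nu$ are unramified outside $S$, so $\nu\chi_a$ determines $a\OO_S$ modulo $n$th powers. This gives (1) and (2).
\end{proof}

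We also need the following standard consequence of Theorem~A. If $\psi$ is a non-principal Hecke character of $K$ of finite order, to a modulus of norm $Q$, then
\begin{equation}\label{lindelof}
\sum_{\N\mathfrak a\le t}\psi(\mathfrak a)\ll t^{1/2}(Qt)^\eps,\qquad \sum_{\substack{\N\mathfrak a\le t\\ \mathfrak a\text{ squarefree}}}\psi(\mathfrak a)\ll t^{1/2}(Qt)^\eps .
\end{equation}
To see this, apply Perron's formula to $L(s,\psi)$ and to $L(s,\psi)/L(2s,\psi^2)$, and use the Lindel\"of bound on the line $\Re s=1/2+\eps$.

\subsection{A root number}

For each ideal $\mathfrak a$ of $\OO_K$ we choose a generator $a$ of $\mathfrak a\OO_S$. We take it to be an $n$th power whenever $\mathfrak a\OO_S$ is one.

\begin{lemma}\label{root}
Let $\pp\ne\qq$ be primes of $\mathcal P_\kappa$, with generators $\varpi$ and $\varpi'$ in $\kappa$. Let $\psi=\chi_{\varpi'/\varpi}$. Then $\psi$ has conductor $\pp\qq$ and root number $\tilde g(\qq)\overline{\tilde g(\pp)}$, and
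\[
\psi(\mathfrak a)=\leg a\qq\overline{\leg a\pp}.
\]
The lemma also holds for $n=2$.
\end{lemma}

\begin{proof}
Put $\beta=\varpi'/\varpi$. Since $\beta\in K_S^{\times n}$, the local character $\psi_v$ is trivial for every $v\in S$. On units, $\psi_\pp$ equals $(\cdot/\pp)$ and $\psi_\qq$ equals $\overline{(\cdot/\qq)}$. At all other places $\psi$ is unramified. This gives the conductor. The product formula, applied to $a$, gives the value $\psi(\mathfrak a)$.

By Tate's formula \cite{Ta}, the local root numbers equal $1$ away from $\pp\qq$. At $v\in\{\pp,\qq\}$, for any uniformizer $z$, the local root number is
\[
\psi_v(z)(\N v)^{-1/2}\sum_{x\bmod v}\overline{\psi_v}(x)\,e_v(x/z),
\]
where $x$ runs over the non-zero residues. We take $z=-\varpi$ at $\pp$ and $z=\varpi'$ at $\qq$. Then $e_v(x/z)=e_S(x/z)$ for $x\in\OO_S$, so the root number of $\psi$ is
\[
\psi_\pp(-\varpi)\,\psi_\qq(\varpi')\,\overline{\tilde g(\pp)}\,\tilde g(\qq).
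\]
The product formula gives $\psi_\pp(-\varpi)=\psi_\qq(-\varpi)^{-1}$. Hence the first two factors have product $\psi_\qq(-\beta)=(\beta,-\beta)_\qq=1$.
\end{proof}

\section{Estimating the sum of the theta coefficients}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm1}}]
We insert Corollary~\ref{atprimes}. Its error term contributes $O(\lambda(\phi))$, and only squarefree $c$ occur in its main term.

By \eqref{recip}, on $\mathcal P_\kappa$ the symbol $\overline{(\varpi/c)}$ equals $(c^{n-1}/\pp)$ times a root of unity that depends only on $c$ and $\kappa$. So Lemma~\ref{twisted} gives, for $1\le t\le x$,
\[
\sum_{\substack{\pp\in\mathcal P_\kappa\\ \N\pp\le t}}\phi(\pp)\overline{\leg\varpi c}\log\N\pp=m_\phi(c)\,t+O\big(\lambda(\phi)\,t^{1/2}(\log x)\log(\Delta_Lx\N c)\big),
\]
where the constants $m_\phi(c)$ satisfy
\begin{equation}\label{msum}
\sum_{c\text{ squarefree}}|m_\phi(c)|\le\lambda(\phi).
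\end{equation}
By \eqref{Vbounds}, for $1\le t\le x$ we have
\[
|a_c(t)|+t|a_c'(t)|\ll(\N c)^{-1/2}\Big(1+\frac{\N c}{\sqrt x}\Big)^{-2}.
\]
By partial summation, the sum in Theorem~\ref{thm1} therefore equals $\sum_cm_\phi(c)\int_1^xa_c(t)\,dt$, up to an error
\[
\ll\lambda(\phi)\,x^{1/2}(\log x)\sum_c\frac{\log(\Delta_Lx\N c)}{(\N c)^{1/2}}\Big(1+\frac{\N c}{\sqrt x}\Big)^{-2}\ll\lambda(\phi)\,x^{3/4}(\log x)\log(\Delta_Lx).
\]

The second estimate in \eqref{Vbounds} shows that, uniformly in $c$,
\[
a_c(t)=g(c)\Psi^*(c)(\N c)^{\frac1n-1}\,t^{-\frac1{2n}}+O(t^{-1/4}).
\]
By \eqref{msum}, this error term contributes $O(\lambda(\phi)x^{3/4})$. The theorem follows, with
\begin{equation}\label{defB}
B_\kappa(\phi)=\sum_{c\text{ squarefree}}\frac{g(c)\Psi^*(c)}{(\N c)^{1-1/n}}\,m_\phi(c).
\end{equation}
This sum is finite by Lemma~\ref{twisted}(1), and it is $O(\lambda(\phi))$ by \eqref{msum}.
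\end{proof}

\section{Evaluating the bias for $n=3$}

In this section $K=F$ and $S=\{\infty,\sqrt{-3}\}$, and the variables $c,d,e,r,r',\varpi$ are primary. For such variables the Gauss sums of Section~\ref{kubota} agree with those of the introduction, and $(c/r)=(r/c)$.

The primary elements occupy nine classes $\kappa$, one for each primary residue modulo $9$. These classes form a set of representatives for $H$, so the corresponding sets $\mathcal P_\kappa$ partition the primes outside $S$. The characters of this group of order nine are $r\mapsto(\eta/r)$ with $\eta\in\mathcal E$. Let $\Psi\in\mathcal M$ be the function that equals $1$ on the primary classes. By Theorem~C we have $\tau(r)=R(1)\overline{\tilde g(r)}$ for squarefree $r$.

We conjugate \eqref{explicit}, and expand the dependence of $V_c$ on the class of $r$ in the characters $(\eta/r)$. For squarefree $r$ we obtain
\begin{equation}\label{cubic}
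\tilde g(r)=\sum_{\eta\in\mathcal E}\leg\eta r\sum_c\frac{\overline{g(r,c)}}{\N c}\,U_{\eta,c}\Big(\frac{\N c}{\sqrt{\N r}}\Big).
\end{equation}
The functions $U_{\eta,c}$ depend on $c$ only modulo $9$. They satisfy \eqref{Vbounds}, with some leading term $u_{\eta,c}\,y^{1/3}$.

Now apply Theorem~\ref{thm1} to $\overline\phi$, sum over the nine classes, and conjugate. This gives the formula of Theorem~\ref{thm2}, with $b(\eta c)$ replaced by
\[
b'(\eta c)=u_{\eta,c}\,\overline{g(c)}\,(\N c)^{-2/3}.
\]
It remains to identify these numbers. Let $\delta=\pi/(4\sqrt3\,\zeta_F(2))$, so that there are $\delta t+O(t^{1/2+\eps})$ primary squarefree elements of norm at most $t$.

\begin{lemma}\label{identify}
For $\eta_0\in\mathcal E$ and $c_0$ primary and squarefree, we have $b'(\eta_0c_0)=R(\eta_0c_0)/\delta$.
\end{lemma}

\begin{proof}
By Theorem~C, the assertion is that $u_{\eta_0,c_0}=R(\eta_0)(\eta_0/c_0)/\delta$. Both sides depend on $c_0$ only modulo $9$, so we may assume that $c_0$ is prime. Put $q=\N c_0$ and $m=\eta_0c_0$. Write $D(s,k)=D(s,k;\Psi)$, and let $D_0(s,k)$ be the same series restricted to moduli prime to $c_0$. We compute the residue of $D_0(s,m)$ at $s=1/3$ in two ways.

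\emph{First computation.} We have $g(m,c_0^2)=q\,\overline{g(\eta_0,c_0)}$. Together with \eqref{gauss}, this gives
\begin{align*}
D(s,\eta_0)&=D_0(s,\eta_0)+g(\eta_0,c_0)\,q^{-1-s}D_0(s,m),\\
D(s,m)&=D_0(s,m)+\overline{g(\eta_0,c_0)}\,q^{-1-2s}D_0(s,\eta_0).
\end{align*}
Hence $(1-q^{-1-3s})D_0(s,m)=D(s,m)-\overline{g(\eta_0,c_0)}\,q^{-1-2s}D(s,\eta_0)$. By Theorem~C,
\begin{equation}\label{res1}
\Res_{s=1/3}D_0(s,m)=\frac{1-q^{-1}}{1-q^{-2}}\,R(m)=\frac{R(m)}{1+q^{-1}} .
\end{equation}

\emph{Second computation.} Put $T(X)=\sum_{\N r\le X}\tilde g(r)\overline{(m/r)}$. Only squarefree $r$ prime to $c_0$ contribute, and for these we insert \eqref{cubic}. If $g(r,c)\ne0$, then $c=d^2e$, where $d\mid r$ and $e$ is squarefree and prime to $r$. Writing $r=dr'$, we have
\[
\overline{g(r,c)}=\leg{d^2e}{r'}\overline{g(d,d^2e)},\qquad |g(d,d^2e)|=(\N d)^{3/2}(\N e)^{1/2}.
\]
So for fixed $\eta$, $d$ and $e$ we are summing the character $(\eta d^2em^2/r')$ over squarefree $r'$, with a smooth weight. Here $d$ and $e$ are squarefree and $(d,ec_0)=1$. Hence the character is principal only when $d=1$, $e=c_0$ and $\eta=\eta_0$.

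By \eqref{lindelof} and partial summation, the non-principal terms contribute
\[
\ll X^\eps\sum_{d,e}\frac{(\N(de))^{\eps}}{(\N(de))^{1/2}}\Big(\frac X{\N d}\Big)^{1/2}\Big(1+\frac{\N(d^2e)}{\sqrt X}\Big)^{-2}\ll X^{3/4+\eps}.
\]
In the principal term we sum $b'(m)(\N r)^{-1/6}+O((\N r)^{-1/4})$ over the squarefree $r$ prime to $c_0$, which have density $\delta/(1+q^{-1})$. Thus
\[
T(X)=\frac65\cdot\frac{\delta\,b'(m)}{1+q^{-1}}\,X^{5/6}+O_m(X^{3/4+\eps}).
\]
Since $D_0(s,m)=\int X^{-1/2-s}\,dT(X)$, its residue at $s=1/3$ is $\delta\,b'(m)/(1+q^{-1})$. Comparing with \eqref{res1} proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm2}}]
Lemma~\ref{identify} says that $b'=b$. The values of $b(c)$ and $b(1)$ follow from Theorem~C.
\end{proof}

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

If $p\not\equiv1\bmod3$, then $S_p=0$. If $p=\varpi\overline\varpi\equiv1\bmod3$, then $S_p=g(\varpi)+g(\overline\varpi)$; see \cite{HBP}. The primes of $F$ of degree two contribute $O(x^{1/2})$ to the sums below.

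For Corollary~\ref{cor1}, we apply Theorem~\ref{thm2} to $LF/F$ and the indicator function of $C$. This extension has group $G$, and $\Delta_{LF}\le\sqrt3\,\Delta_L$. The only character $\chi_{\eta c}$ that factors through $G$ is the trivial one. So $B(\phi)=b(1)|C|/|G|$.

For Corollary~\ref{cor2}, we take $L=F(\sqrt[3]2,\sqrt[3]5,\sqrt[3]{11})$, which has degree $27$ over $F$. Let $\phi$ be the indicator function of the two elements at which $\chi_2=\chi_5=\chi_{11}\ne1$. It selects the primes above $\mathcal A$ among those of degree one. The characters $\chi_{\eta c}$ that factor through $G$ are those for which $\eta=1$ and $c$ is a product of $k$ distinct elements of $\{-2,-5,-11\}$. For these, $\hat\phi(\overline\chi_c)=(\omega^k+\omega^{-k})/27$.

For a rational prime $q\equiv2\bmod3$, the cubic symbol modulo $q$ is trivial on the rational integers prime to $q$, and $g(-q)=q$. So $\tilde g(c)=1$ for these $c$, by \eqref{gauss}. Hence $B(\phi)=2b(1)\vartheta/27$. \qed

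\section{Estimates for Gauss sums of order $n\ge4$}

Let $X$ be large and $X<X'\le2X$. In this section $\pp$ runs over the primes of $\mathcal P_\kappa$ with $X<\N\pp\le X'$. By dyadic subdivision, Theorem~\ref{thm3} follows from the same bound for
\[
\Sigma=\sum_\pp\tilde g(\pp)\phi(\pp)\log\N\pp .
\]
Put $U=X^{1/2}$, and let $\qq$ run over the primes of $\mathcal P_\kappa$ with $2U<\N\qq\le4U$. Fix a non-zero smooth function $w\ge0$ supported in $[1,2]$, with Mellin transform $\widetilde w$. The letters $\uu$ and $\hh$ denote ideals of $\OO_K$, and $u$ and $h$ are their chosen generators in $\OO_S$.

\subsection{An identity for $\Sigma$}

Let $\gamma(s)=d_K^{s/2}((2\pi)^{-s}\Gamma(s))^{n_K/2}$. For any $\sigma>-1/2$, put
\begin{equation}\label{wstar}
w^*(y)=\frac1{2\pi i}\int_{(\sigma)}\frac{\gamma(\frac12+s)}{\gamma(\frac12-s)}\,\widetilde w(-s)\,y^{-s}\,ds .
\end{equation}
Lemma~\ref{root}, Mellin inversion and the functional equation of $L(s,\psi)$ give
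\begin{equation}\label{summation}
\tilde g(\pp)\sum_\uu\leg u\qq\overline{\leg u\pp}\frac{w(\N\uu/U)}{\sqrt{\N\uu}}
=\tilde g(\qq)\sum_\hh\leg h\pp\overline{\leg h\qq}\frac1{\sqrt{\N\hh}}\,w^*\Big(\frac{U\N\hh}{\N(\pp\qq)}\Big).
\end{equation}

Call $\uu$ \emph{degenerate} if $\uu\OO_S$ is an $n$th power. Since $\N\uu\le2U$, the ideal $\uu$ is prime to $\pp\qq$. So for degenerate $\uu$ both symbols on the left equal $1$. We multiply \eqref{summation} by $\phi(\pp)(\log\N\pp)(\log\N\qq)$, and sum over $\pp$ and $\qq$. This gives
\begin{equation}\label{MJ}
M\Sigma+J^{(1)}=J^{(2)} .
\end{equation}
Here $J^{(2)}$ comes from the right side, $J^{(1)}$ comes from the non-degenerate $\uu$, and
\begin{equation}\label{Mlower}
M=\sum_\qq\log\N\qq\sum_{\uu\text{ degenerate}}\frac{w(\N\uu/U)}{\sqrt{\N\uu}}\gg U^{\frac12+\frac1n}.
\end{equation}

\subsection{Bounding $J^{(1)}$}

\begin{lemma}\label{J1}
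We have $J^{(1)}\ll\lambda(\phi)X^{1+\eps}U^{1/2}$.
\end{lemma}

\begin{proof}
For non-degenerate $\uu$, put
\[
\alpha_\uu=\frac{w(\N\uu/U)}{\sqrt{\N\uu}}\sum_\qq\leg u\qq\log\N\qq .
\]
By Lemma~\ref{twisted}(2) we have $\alpha_\uu\ll X^\eps$. The Cauchy--Schwarz inequality gives
\[
|J^{(1)}|^2\ll\lambda(\phi)^2X\sum_\pp\Big|\sum_\uu\alpha_\uu\overline{\leg u\pp}\Big|^2\log\N\pp .
\]
We expand the square and apply Lemma~\ref{twisted}(2) with $a=u^{n-1}u'$. A pair $(\uu,\uu')$ contributes $O(X^{1/2+\eps})$ to the sum over $\pp$, unless $\uu\OO_S$ and $\uu'\OO_S$ agree modulo $n$th powers. In that case it contributes $O(X^{1+\eps})$. Classifying these exceptional pairs by their common $n$th-power-free part $\mathfrak a$, we see that their number is
\[
\ll\sum_{\N\mathfrak a\le2U}\Big(\frac U{\N\mathfrak a}\Big)^{2/n}\ll U .
\]
So the sum over $\pp$ is $\ll X^\eps(XU+X^{1/2}U^2)\ll X^{1+\eps}U$.
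\end{proof}

\subsection{Bounding $J^{(2)}$}

\begin{lemma}\label{J2}
For $n\ge4$ we have $J^{(2)}\ll\lambda(\phi)X^{1+\eps}U^{1/2}\log(2\Delta_L)$.
\end{lemma}

\begin{proof}
We have $\N(\pp\qq)/U\le8X$, and $w^*$ decays rapidly. So the terms with $\N\hh>Y:=X^{1+\eps}$ contribute $O(\lambda(\phi))$. In the remaining terms we insert \eqref{wstar} on the line $s=-\frac12+\eps+it$. This gives
\[
J^{(2)}\ll\lambda(\phi)+X^{-1/2+\eps}\sup_{t}\frac1{1+|t|}\sum_{\N\hh\le Y}|P_\hh T_\hh|,
\]
where
\[
P_\hh=\sum_\pp\phi(\pp)\leg h\pp\Big(\frac{\N\pp}X\Big)^s\log\N\pp,\qquad
T_\hh=\sum_\qq\tilde g(\qq)\overline{\leg h\qq}\Big(\frac{\N\qq}U\Big)^s\log\N\qq .
\]
By Lemma~\ref{twisted} and partial summation,
\begin{equation}\label{Ph}
P_\hh\ll X|\mu_\phi(h)|+(1+|t|)\,\lambda(\phi)X^{1/2+\eps}\log(2\Delta_L).
\end{equation}

We first treat the second term of \eqref{Ph}. For $\qq\ne\qq'$, Lemma~\ref{root} shows that $\hh\mapsto(h/\qq')\overline{(h/\qq)}$ is a non-principal Hecke character. By \eqref{lindelof},
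\[
\sum_{\N\hh\le Y}|T_\hh|^2\ll X^\eps\big(YU+Y^{1/2}U^2\big)\ll X^{1+\eps}U .
\]
Hence $\sum_{\N\hh\le Y}|T_\hh|\ll X^{1+\eps}U^{1/2}$, and this term gives the stated bound.

For the first term of \eqref{Ph} we use the trivial bound $T_\hh\ll U$. There are $O(Y^{1/n})$ ideals $\hh$ of norm at most $Y$ for which $\hh\OO_S$ lies in a given class modulo $n$th powers. By Lemma~\ref{twisted}(1), this term therefore contributes
\[
\ll\lambda(\phi)X^{1/2+\eps}\,U\,Y^{1/n}\ll\lambda(\phi)X^{1+\frac1n+\eps}.
\]
Finally, $X^{1/n}\le U^{1/2}$ because $n\ge4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm3}}]
By \eqref{MJ}, \eqref{Mlower} and Lemmas~\ref{J1} and~\ref{J2},
\[
\Sigma\ll\lambda(\phi)X^{1+\eps}U^{-1/n}\log(2\Delta_L)=\lambda(\phi)X^{1-\frac1{2n}+\eps}\log(2\Delta_L).\qedhere
\]
\end{proof}

\subsection{Proof of Corollary \ref{cor3}}

Take $K=F$ and $S=\{\infty,2,\sqrt{-3}\}$. For a primary prime $\varpi\nmid2$, let $\tilde g_k(\varpi)$ be the normalized Gauss sum of order $k\in\{2,3,6\}$. The Hasse--Davenport duplication formula, applied to the cubic symbol, gives
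\[
\tilde g_3(\varpi)^2=\overline{\leg4\varpi}_3\leg{-1}\varpi_6\,\tilde g_2(\varpi)\,\tilde g_6(\varpi).
\]

Let $\kappa\in F_S^\times/F_S^{\times6}$ be the class of a primary prime $\varpi\nmid 2$. Then $\mathcal P_\kappa$ consists of the primes whose primary generator lies in $\kappa$. Indeed, comparing valuations at $2$ and $\sqrt{-3}$, and then residues modulo $3$, shows that a generator in $\kappa$ differs from the primary one by a sixth power. On $\mathcal P_\kappa$ the two residue symbols above are constant, by \eqref{recip}. So is $\tilde g_2$, by Lemma~\ref{root}, since a quadratic character has root number $1$. Hence Theorem~\ref{thm3} with $n=6$ applies to $\tilde g_3(\varpi)^2$.

Write $\tilde g_3(\varpi)=e^{i\theta_\varpi}$. If $p=\N\varpi$ is prime, then $S_p=2\sqrt p\cos\theta_\varpi$. Put
\[
f_\pm(\theta)=\Big(\pm\cos\theta-\frac9{20}\Big)(1\pm\cos\theta)=\frac1{20}\pm\frac{11}{20}\cos\theta+\frac12\cos2\theta .
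\]
Let $\phi$ be the indicator function of $C$ on $G'=\Gal(L/F)$. By \eqref{cheb} and Theorems~\ref{thm2} and~\ref{thm3},
\[
\sum_{\N\varpi\le x}f_\pm(\theta_\varpi)\phi(\varpi)\log\N\varpi=\frac1{20}\cdot\frac{|C|}{|G'|}\,x+O\big(|C|^{1/2}x^{11/12+\eps}\log\Delta_L\big).
\]
The primes of degree two may be removed within the error term. Each remaining rational prime with $\sigma_p=C$ is counted twice.

We have $|G'|\log\Delta_L\le\log d_L$. So if $x\ge c(\eps)(\log d_L)^{12+\eps}$ with $c(\eps)$ large, then the error terms here and in \eqref{cheb} are as small a multiple of $|C|x/|G'|$ as we wish. Finally, $f_\pm\le11/10$ everywhere, and $f_\pm(\theta)\le0$ unless $\pm\cos\theta>9/20$. Since $\frac1{20}\cdot\frac{10}{11}>\frac1{25}$, the corollary follows. \qed

\end{document}
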